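\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\PP}{\mathsf{PP}}
\newcommand{\UPP}{\mathsf{UPP}}
\newcommand{\MAJ}{\mathsf{MAJ}}
\newcommand{\XOR}{\mathsf{XOR}}
\newcommand{\ORT}{\mathsf{ORT}}
\newcommand{\SEL}{\mathsf{SEL}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pmo}{\{-1,1\}}
\newcommand{\sdeg}{\deg_{\pm}}
\newcommand{\mon}{\mathrm{mon}_{\pm}}
\newcommand{\mar}{\mathrm{mar}}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\sr}{\mathrm{sr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Sign degree and communication complexity of intersections of majorities}
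\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Beigel, Reingold and Spielman showed that the intersection of $k$ majorities, each on $n$ bits, is the sign of a polynomial of degree $O(k\log k\log n)$. This was known to be optimal for constant $k$. We determine the optimal degree, up to a constant factor, for all $k$ and $n$. Our results are the following.
\begin{itemize}
\item The sign degree of the intersection is $\Theta\big(k\log k\cdot\log\frac{n}{k^2\log k}\big)$ if $n\ge 2k^2\log k$, and $\Theta(\min\{n,\sqrt{n\log k}\})$ otherwise. In particular, none of the three factors in $k\log k\log n$ can be improved when $k\le n^{1/2-\epsilon}$.
\item For $k\le n^{1/2-\epsilon}$, the smallest Threshold of Parity circuit for this function has size $n^{\Theta(k\log k\log n)}$, and the associated $\XOR$ function has $\PP$ communication complexity $\Theta(k\log k\log^2n)$.
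\item For $k$ between a constant and $n^{1/100}$, the same $\XOR$ function has sign rank $n^{\Theta(k\log k\log n)}$. Thus no choice of features improves on the exponent in the algorithm of Klivans, O'Donnell and Servedio for learning intersections of majorities.
\end{itemize}
The lower bounds come from a second moment argument, which examines a polynomial only on inputs where at most two of the majorities are false.
\end{abstract}

\section{Introduction}\label{sec:intro}

We study three standard ways of measuring the cost of writing a boolean function $f$ as the sign of a real valued one. The \emph{sign degree} of $f$, also called its threshold degree, is the least degree of a polynomial that has the sign of $f$ everywhere. Its \emph{signed monomial complexity} is the least number of monomials in such a polynomial. When $f$ is a matrix, its \emph{sign rank} is the least rank of a real matrix with the same signs. Paturi and Simon \cite{PS86} proved that the logarithm of the sign rank is the communication complexity of $f$ in the unbounded error model $\UPP$. Charging protocols for a small advantage as well gives the model $\PP$ of Babai, Frankl and Simon \cite{BFS86}.

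Majority is easy under all these measures. It is far less clear what happens when several majorities are combined by an \textsf{AND} gate. Beigel, Reingold and Spielman \cite{BRS95}, in proving that $\PP$ is closed under intersection, gave the following construction. Approximate each majority to error about $1/k$ by a rational function of degree $O(\log k\log n)$, following Newman \cite{New64}. Then add the $k$ approximants and clear denominators. The resulting polynomial has degree $O(k\log k\log n)$. Klivans, O'Donnell and Servedio \cite{KOS04} used it to learn intersections of $k$ majorities under every distribution in time $n^{O(k\log k\log n)}$, and Klivans and Servedio \cite{KS08} adapted it to halfspaces with a margin. Is this construction optimal?

For $k=2$ the question was answered in several steps. Minsky and Papert \cite{MP69} proved that the sign degree is unbounded. O'Donnell and Servedio \cite{OS10} proved a bound of $\Omega(\log n/\log\log n)$, and Sherstov \cite{She13} obtained $\Omega(\log n)$, which is tight for every constant $k$. Bun, Mande and Thaler \cite{BMT21} extended this to a sign rank bound of $n^{\Omega(\log n)}$. Recently, Bun and Juvekar \cite{BJ26} showed that the class $\UPP^{cc}$ is not closed under intersection. By \cite{BRS95}, such a separation needs functions outside $\PP^{cc}$, so it does not decide the case of majorities.

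Less is known when $k$ grows. The work of Minsky and Papert gives sign degree $\Omega(\min\{k,\sqrt n\})$. Klivans and Sherstov \cite{KS07} showed that intersections of $k$ low weight halfspaces can require $\min\{2^{\Omega(\sqrt n)},n^{\Omega(k/\log k)}\}$ monomials. Sherstov \cite{She13} proved that the rational approximants used above have optimal degree, but this does not exclude a cheaper way of combining cruder approximants. His later composition theorem \cite{She18} relates the sign degree of a $k$-fold disjunction to one-sided rational approximation. It loses a factor of $\log k$, and for majority it cannot yield more than $\Omega(k\log n)$. Nor is it obvious that the factor $\log k$ should be there. It comes from a union bound over the $k$ majorities, and for uniform approximation by polynomials the corresponding factor can always be removed \cite{She13r}.

In this work we show that the factor is necessary, and we find the sign degree in the entire range of $k$ and $n$.

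\subsection{Our Results}

Let $F_{k,n}$ denote the \textsf{AND} of $k$ majorities on disjoint blocks of $n$ variables each.

\subsubsection{Sign degree}

\begin{theorem}\label{thm:degree}
For all integers $k,n\ge2$,
\[
\sdeg(F_{k,n})=\begin{cases}
\Theta\left(k\log k\cdot\log\dfrac{n}{k^2\log k}\right)&\text{if }n\ge2k^2\log k,\\[2ex]
\Theta\left(\min\{n,\sqrt{n\log k}\}\right)&\text{otherwise.}
\end{cases}
\]
\end{theorem}

So the construction of \cite{BRS95} is optimal for $k\le n^{1/2-\epsilon}$, and it can be improved as $k$ approaches $\sqrt n$.

The proof also applies to real inputs. Let $\ORT_k(t_1,\dots,t_k)$ equal $1$ if all the $t_i$ are positive, and $-1$ otherwise. When each $|t_i|$ lies in $[\gamma,1]$, the two constructions in \cite{KS08} sign represent $\ORT_k$ with degrees $O(k\log k\log(1/\gamma))$ and $O(\log k/\sqrt\gamma)$. Define
\[
\Lambda(k,R)=\begin{cases}k\log(R/k^2)&\text{if }R\ge2k^2,\\ \sqrt R&\text{otherwise.}\end{cases}
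\]

\begin{theorem}\label{thm:margin}
There is a constant $\gamma_0>0$ such that for all $k\ge2$ and $0<\gamma\le\gamma_0$, the least degree of a polynomial that sign represents $\ORT_k$ on $\{t\in\R^k:\gamma\le|t_i|\le1\text{ for all }i\}$ is $\Theta(\log k\cdot\Lambda(k,1/\gamma))$.
\end{theorem}

\subsubsection{$\PP$ complexity and Threshold of Parity circuits}

The function $\MAJ_n\circ\XOR$ has $\PP$ complexity $O(\log n)$, and $F_{k,n}\circ\XOR$ is the intersection of $k$ copies of it. We determine the cost of this intersection.

\begin{theorem}\label{thm:pp}
Fix $0<\epsilon<1/2$. For $2\le k\le n^{1/2-\epsilon}$,
\[
\mon(F_{k,n})=n^{\Theta(k\log k\log n)}\qquad\text{and}\qquad\PP(F_{k,n}\circ\XOR)=\Theta(k\log k\log^2n).
\]
\end{theorem}

\subsubsection{$\UPP$ complexity}

\begin{theorem}\label{thm:upp}
There is a constant $k_0$ such that for $k_0\le k\le n^{1/100}$,
\[
\sr(F_{k,n}\circ\XOR)=n^{\Theta(k\log k\log n)}.
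\]
Equivalently, $\UPP(F_{k,n}\circ\XOR)=\Theta(k\log k\log^2n)$.
\end{theorem}

Each row of this matrix is an intersection of $k$ majorities of literals. Hence every feature space in which all these concepts are halfspaces has dimension $n^{\Omega(k\log k\log n)}$, which matches \cite{KOS04}. To the best of our knowledge, a matching bound was previously known only for constant $k$ \cite{BMT21}.

\begin{remark}
We have not optimized any constants, including the exponent $1/100$. Our proof of Theorem~\ref{thm:upp} does not cover the full range of $k$ in Theorem~\ref{thm:pp}.
\end{remark}

\subsection{Proof outline}

\subsubsection{Sign degree}

After symmetrization, we have a polynomial $P(t_1,\dots,t_k)$ of degree $D$ that is positive on the integer points of the positive orthant and negative on those of the other orthants. We choose two sets of positive integers. The set $G$ has $z$ points in each of $2\sigma$ consecutive dyadic intervals. Above it lies a set $H$ of $D+1$ quadratically spaced points. Think of $z$ as a small multiple of $\log k$ and of $\sigma$ as a small multiple of $\log n$. Lagrange interpolation supplies natural weights $\mu$ on $G\cup H$, and we consider the distribution $\pi$ proportional to $P(t)\prod_i\mu(t_i)$. The proof has three steps.

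First, the weighted sum of a univariate polynomial over $-G$ equals its weighted sum over $G\cup H$ against a fixed function $h$, where $|h|\le M=e^{O(z)}$. Since $P$ is negative when two of its arguments are negative, $\E_\pi[h(t_i)h(t_j)]<0$ for $i\ne j$. So $\sum_ih(t_i)$ has second moment at most $kM^2$.

Second, if $D\le k\sigma z/4$, then in each monomial of $P$ most variables have degree less than $\sigma z$. Polynomials of such small degree have almost no mass on $H$. We deduce that under $\pi$ a constant fraction of the coordinates lie in $G$.

Third, interpolating in the opposite direction shows that mass on $G$ forces mass on $-G$, up to a factor $M$. So the mean of $\sum_ih(t_i)$ has absolute value $\Omega(k/M)$. Together with the first step, this gives $k=O(M^4)$, which is false for our choice of $z$.

Geometrically spaced nodes go back to Newman \cite{New64}, and were used in dual witnesses for majority in \cite{She13,BMT21}. Quadratically spaced nodes were used by \v{S}palek \cite{Spa08} in a dual witness for \textsf{OR}. Our weights on $G$ are a discrete analogue of the log-normal density in Stieltjes' example of an indeterminate moment problem.

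\subsubsection{$\PP$ complexity}

Krause and Pudl\'ak \cite{KP97} converted sign degree into monomial complexity by composing with a selector. Chattopadhyay and Mande \cite{CM17} showed that a symmetric function composed with a two-way selector can be obtained from a larger symmetric function by substituting monomials. They also showed that the margin of $f$ determines the discrepancy of $f\circ\XOR$. We use these techniques with a selector of polynomial size, which gains a factor of $\log n$ in the exponent.

\subsubsection{$\UPP$ complexity}

The method of Sherstov \cite{She11} and Razborov and Sherstov \cite{RS10} requires a dual witness that is nowhere too small. We obtain one without constructing it explicitly. Our second moment argument tolerates errors: a low degree polynomial that violates the sign conditions by at most $1$ has a symmetrization bounded by $n^{O(D)}$. The required witness then follows from linear programming duality.

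\section{Preliminaries}\label{sec:prelims}

We write $\log$ for the logarithm to base $2$ and $\ln$ for the natural logarithm.

\subsection{Types of functions}

For $x\in\pmo^n$, let $\MAJ_n(x)=1$ if $\sum_jx_j>0$, and $-1$ otherwise. The function $F_{k,n}:(\pmo^n)^k\to\pmo$ equals $1$ exactly when $\MAJ_n$ equals $1$ on every block. For a function $f$ on a cube, $f\circ\XOR$ is the matrix whose $(x,y)$ entry is $f(xy)$, the product being coordinatewise. For any other boolean $g$, $f\circ g$ is obtained by replacing each variable of $f$ by a copy of $g$ on fresh variables.

\subsection{Polynomials}

A polynomial $p$ \emph{sign represents} $f$ on a set if $fp>0$ on that set. We write $\sdeg(f)$ and $\mon(f)$ for the least degree and the least number of monomials of a polynomial that sign represents $f$ on the cube. The latter is the size of the smallest Threshold of Parity circuit for $f$.

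We write $\widehat p(S)$ for the coefficient of $\prod_{j\in S}x_j$ in the multilinear form of $p$. The \emph{weight} of $p$ is $\sum_S|\widehat p(S)|$; it is subadditive and submultiplicative. The \emph{margin} $\mar(f)$ is the maximum of $\min_xf(x)p(x)$ over polynomials $p$ of weight at most $1$.

\begin{fact}[Symmetrization \cite{MP69}]\label{fact:sym}
Let $p$ have degree at most $D$ on $(\pmo^n)^k$, and put $t_i=\lfloor\frac12\sum_jx_{ij}\rfloor$. The average of $p$ over all permutations of the variables within each block equals $P(t_1,\dots,t_k)$ for a real polynomial $P$ of degree at most $D$.
\end{fact}

Here $|t_i|\le\lceil n/2\rceil$, and $t_i$ attains every integer value with $|t_i|\le\lfloor n/2\rfloor$. If no $t_i$ is zero, then $F_{k,n}(x)=\ORT_k(t)$. We use the following result only for bounded $k$.

\begin{theorem}[Sherstov \cite{She13}]\label{thm:two}
$\sdeg(F_{2,n})=\Omega(\log n)$.
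\end{theorem}

Let $T_m$ be the Chebyshev polynomial of degree $m$. It satisfies $|T_m|\le1$ on $[-1,1]$ and $T_m(\cos\frac{\pi}{2m})=0$. It is strictly increasing on $[1,\infty)$, with $T_m(1)=1$ and $T_m(1+\delta)\ge1+m^2\delta$ for $\delta\ge0$.

\subsection{Communication complexity}

Consider private coin protocols that compute a sign matrix $F$ correctly with probability at least $1/2+\delta$ on every input, for some $\delta>0$. The least number of bits sent by such a protocol is $\UPP(F)$. The least value of the number of bits plus $\log(1/\delta)$ is $\PP(F)$. We write $\sr(F)$ for the sign rank, so that $\UPP(F)=\log\sr(F)\pm O(1)$ \cite{PS86}. The discrepancy $\disc(F)$ is the minimum, over distributions $\lambda$ on the entries, of the maximum over rectangles $Q$ of $|\sum_{(x,y)\in Q}\lambda(x,y)F(x,y)|$.

\begin{theorem}[Klauck \cite{Kla07}]\label{thm:klauck}
If each player has $\nu$ input bits, then
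\[
\Omega(\log(1/\disc(F)))\le\PP(F)\le O(\log(1/\disc(F))+\log\nu).
\]
\end{theorem}

\begin{theorem}[Chattopadhyay and Mande \cite{CM17}]\label{thm:cm}
For every boolean function $f$,
\[
\disc(f\circ\XOR)\le\mar(f)\le4\,\disc(f\circ\XOR).
\]
\end{theorem}

Forster et al.\ \cite{FKLMSS01} proved that a real $q\times q$ matrix $W$ without zero entries has sign rank at least $q\min_{x,y}|W_{xy}|/\|W\|$, where $\|W\|$ is the spectral norm. The symmetric matrix $g\circ\XOR$ has eigenvalues $q\,\widehat g(S)$, which gives the following.

\begin{theorem}[\cite{FKLMSS01}]\label{thm:forster}
If $g$ sign represents $f$, then $\sr(f\circ\XOR)\ge\min_x|g(x)|\big/\max_S|\widehat g(S)|$.
\end{theorem}

\section{Interpolating univariate polynomials}\label{sec:interp}

In this section we define the nodes and their weights, and prove the two properties of them that we need. Fix integers $z\ge1$, $\sigma\ge111$ and $D\ge1$, and put $M=e^{21z}$.

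\subsection{Nodes and weights}

\begin{definition}\label{def:nodes}
Let $b_\ell=4^\sigma\ell^2/z$, and define
\[
G=\{2^q(z+r):0\le q<2\sigma,\ 0\le r<z\},\qquad H=\{\lfloor b_\ell\rfloor:2z\le\ell\le2z+D\},\qquad A=G\cup H.
\]
Let $G_0$ consist of the $\sigma z$ smallest elements of $G$, and $G_1$ of the other $\sigma z$. Put
\[
Z_G(x)=\prod_{a\in G}(x-a),\qquad Z_H(x)=\prod_{a\in H}(1-x/a),
\]
\[
w(a)=\frac1{\sqrt a\,|Z_G'(a)|}\quad(a\in G),\qquad w(a)=\frac1{\sqrt a\,Z_G(a)\,|Z_H'(a)|}\quad(a\in H).
\]
Finally, let $\mu=w$ on $G$ and $\mu=e^{24z}w$ on $H$.
\end{definition}

Note that $|H|=D+1$ and that
\begin{equation}\label{eq:range}
\min A=z,\qquad\max A\le4^\sigma(2z+D)^2/z.
\end{equation}
Every $a\in G$ is at most $4^\sigma z-1$. Hence for $a\in G$ and $\ell\ge2z$,
\begin{equation}\label{eq:gap}
\frac a{\lfloor b_\ell\rfloor}\le\frac{4^\sigma z-1}{b_\ell-1}\le\Big(\frac z\ell\Big)^2\le\frac14.
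\end{equation}
We also use that $\sum_{\ell\ge2z}(2z/\ell)^2\le1+2z\le3z$.

\begin{claim}\label{claim:est}
The following estimates hold.
\begin{enumerate}
\item For $y\in G$, the product $\Gamma(y)=\prod_{a\in G\setminus\{y\}}\frac{a+y}{|a-y|}$ is at most $e^{15z}$.
\item For every $a>0$, $\sum_{y\in G}\frac{\sqrt{ay}}{a+y}\le14z$.
\item If $|x|\le\max G$, then $e^{-z}\le Z_H(x)\le e^z$.
\item For $y=\lfloor b_\ell\rfloor\in H$, $\prod_{a\in H\setminus\{y\}}\frac a{|a-y|}\le2e^{5z}\big(\frac\ell{2z}\big)^{4z}$.
\end{enumerate}
\end{claim}

\begin{proof}
Consecutive elements of $G$ have ratio at least $1+\frac1{2z}\ge e^{1/(3z)}$. If $a$ and $y$ are $j$ places apart in $G$, then $\frac{a+y}{|a-y|}=\coth(\frac12|\ln\frac ay|)\le\coth\frac j{6z}$. Therefore
\[
\ln\Gamma(y)\le2\sum_{j\ge1}\ln\coth\frac j{6z}\le12z\int_0^\infty\ln\coth u\,du=\frac{3\pi^2}2z\le15z,
\]
which is Part 1. Since $\frac{\sqrt{ay}}{a+y}\le e^{-|\ln(a/y)|/2}$, the sum in Part 2 is at most $2\sum_{j\ge0}e^{-j/(6z)}\le2(1+6z)\le14z$.

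For Part 3, Equation \eqref{eq:gap} shows that the numbers $|x|/a$, for $a\in H$, are at most $1/4$ and sum to at most $3z/4$. It remains to use $e^{-4u/3}\le1-u\le1+u\le e^u$ for $0\le u\le1/4$.

For Part 4, let $a=\lfloor b_j\rfloor$ with $j\ne\ell$. Then $|a-y|\ge|b_j-b_\ell|(1-\delta_j)$, where $\delta_j=z/(4^\sigma|j^2-\ell^2|)$. We have $\delta_j\le1/2$ and $\sum_j\delta_j\le4^{-\sigma}z\sum_{j\ne\ell}(j-\ell)^{-2}\le z/2$. So $\prod_j(1-\delta_j)^{-1}\le e^z$. With $m=2z+D$, the product in question is thus at most
\[
e^z\prod_{\substack{2z\le j\le m\\j\ne\ell}}\frac{j^2}{|j^2-\ell^2|}
=e^z\cdot\frac{2\,m!^2}{(m+\ell)!\,(m-\ell)!}\cdot\prod_{1\le j<2z}\frac{\ell^2-j^2}{j^2}
\le2e^z\left(\frac{\ell^{2z}}{(2z)!}\right)^2\le2e^z\Big(\frac{e\ell}{2z}\Big)^{4z}.
\]
Here the middle fraction is the value of the full product over $1\le j\le m$, $j\neq\ell$, and it is at most $2$.
\end{proof}

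\subsection{Crossing the origin}

The next lemma passes from $G$ to $-G$, and back, at a cost that depends on neither $\sigma$ nor $D$.

\begin{lemma}\label{lem:cross}
For each $s\in\pmo$ there is a function $c_s:A\to[-M,M]$ such that every univariate polynomial $p$ of degree at most $D$ satisfies
\[
\sum_{y\in G}w(y)p(-sy)=\sum_{a\in G}c_s(a)w(a)p(sa)+\sum_{a\in H}c_s(a)w(a)p(a).
\]
\end{lemma}

\begin{proof}
The polynomial $Z(x)=Z_G(sx)Z_H(x)$ has more than $D$ zeros, all simple, and they form the set $sG\cup H$. Fix $y\in G$ and let $x_0=-sy$. By Lagrange interpolation,
\[
p(x_0)=\sum_{\xi\in sG\cup H}\frac{Z(x_0)}{Z'(\xi)(x_0-\xi)}\,p(\xi).
\]
Since $|Z_G(-y)|=2y\,\Gamma(y)|Z_G'(y)|$, Parts 1 and 3 of Claim~\ref{claim:est} give $w(y)|Z(x_0)|\le2e^{16z}\sqrt y$. We bound the denominators in two cases.
\begin{itemize}
\item If $\xi=sa$ with $a\in G$, then $|Z'(\xi)|\ge e^{-z}/(\sqrt a\,w(a))$ by Part 3, and $|x_0-\xi|=a+y$.
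\item If $\xi=a\in H$, then $|Z'(\xi)|\ge1/(\sqrt a\,w(a))$ because $|Z_G(sa)|\ge Z_G(a)$. By Equation \eqref{eq:gap}, $|x_0-\xi|\ge a-y\ge\frac35(a+y)\ge e^{-z}(a+y)$.
\end{itemize}
In both cases, the coefficient of $p(\xi)$ in $w(y)p(x_0)$ has absolute value at most $2e^{17z}\frac{\sqrt{ay}}{a+y}w(a)$. Summing over $y\in G$ and using Part 2 gives the identity, with $|c_s(a)|\le28ze^{17z}\le M$.
\end{proof}

\subsection{Polynomials of small degree}

Give $\R^A$ the norm $\|\varphi\|=\sum_a\mu(a)|\varphi(a)|$, and give linear maps on $\R^A$ the induced operator norm. Let $\Pi\varphi$ be the restriction to $A$ of the polynomial of degree less than $\sigma z$ that agrees with $\varphi$ on $G_0$. Let $\mathbf 1_H$ denote multiplication by the indicator of $H$.

\begin{lemma}\label{lem:proj}
Both $\|\Pi\|$ and $\|I-\Pi\|$ are at most $e^{16z}$, and $\|\mathbf 1_H\Pi\|\le e^{-80z}$.
\end{lemma}

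\begin{proof}
For $i\in G_0$, let $\lambda_i$ be the Lagrange basis polynomial for the nodes $G_0$ with $\lambda_i(i)=1$. Then
\[
\|\Pi\|=\max_{i\in G_0}\sum_{y\in A}\frac{\mu(y)|\lambda_i(y)|}{\mu(i)},
\]
and $\|\mathbf 1_H\Pi\|$ is given by the same formula with the sum restricted to $H$. Fix $i$. The points of $G_0$ contribute $1$ to the sum.

If $y\in G_1$ has exactly $j$ elements of $G_1$ below it, then
\[
\frac{w(y)|\lambda_i(y)|}{w(i)}=\sqrt{\frac iy}\prod_{a\in G_1\setminus\{y\}}\frac{a-i}{|a-y|}\le\Gamma(y)\prod_{a\in G_1\setminus\{y\}}\frac a{a+y}\le2^{-j}e^{15z}.
\]
So $G_1$ contributes at most $2e^{15z}$.

If $y=\lfloor b_\ell\rfloor\in H$, then
\[
\frac{w(y)|\lambda_i(y)|}{w(i)}=\sqrt{\frac iy}\cdot\frac y{y-i}\cdot\prod_{a\in G_1}\frac{a-i}{y-a}\cdot\prod_{a\in H\setminus\{y\}}\frac a{|a-y|}.
\]
By Equation \eqref{eq:gap}, the first two factors multiply to at most $1$, and each of the $\sigma z$ factors indexed by $G_1$ is at most $\frac13(2z/\ell)^2$. By Part 4 of Claim~\ref{claim:est}, the whole expression is at most
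\[
2e^{5z}\,3^{-\sigma z}(2z/\ell)^{(2\sigma-4)z}\le2e^{(5-\sigma)z}(2z/\ell)^2.
\]
Summing over $\ell$ gives at most $6ze^{(5-\sigma)z}\le e^{(7-\sigma)z}$. Since $\mu=e^{24z}w$ on $H$, the set $H$ contributes at most $e^{(31-\sigma)z}\le e^{-80z}$. Finally, both $\|\Pi\|$ and $\|I-\Pi\|$ are at most $3+2e^{15z}\le e^{16z}$.
\end{proof}

\section{Sign degree of intersections of majorities}\label{sec:degree}

In this section we prove Theorems~\ref{thm:degree} and~\ref{thm:margin}.

\subsection{The second moment argument}

We keep the notation of Section~\ref{sec:interp}. Let $B=A\cup(-G)$, and put $\mu(-y)=w(y)$ for $y\in G$. For $t\in B^k$, write $\mu(t)=\prod_i\mu(t_i)$. For a $k$-variate polynomial $P$, write $\|P\|=\sum_{t\in A^k}\mu(t)|P(t)|$. If $\|P\|>0$, let $\pi$ be the distribution on $A^k$ given by $\pi(t)=\mu(t)|P(t)|/\|P\|$.

\begin{lemma}\label{lem:local}
If $\deg P\le k\sigma z/4$ and $\|P\|>0$, then $\sum_{i=1}^k\Pr_\pi[t_i\in G]\ge6k/13$.
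\end{lemma}

\begin{proof}
View $P$ as a function on $A^k$, and let $\Pi_i$ denote $\Pi$ acting on coordinate $i$. In each monomial of $P$, at most $k/4$ variables have exponent $\sigma z$ or more. For every other variable $t_i$, the operator $I-\Pi_i$ annihilates the monomial. Expanding $\prod_i((I-\Pi_i)+\Pi_i)$ therefore gives
\[
P=\sum_{U\subseteq[k],\ |U|\le k/4}\ \prod_{i\in U}(I-\Pi_i)\prod_{i\notin U}\Pi_i\,P.
\]
Fix $V\subseteq[k]$ with $|V|\ge k/2$, and multiply both sides by the indicator that $t_i\in H$ for all $i\in V$. Each term becomes a tensor product of $k$ operators applied to $P$. All of these operators have norm at most $e^{16z}$, and at least $|V\setminus U|\ge k/4$ of them equal $\mathbf 1_H\Pi$. Operator norms on weighted $\ell_1$ spaces multiply under tensor products. So by Lemma~\ref{lem:proj},
\[
\Pr_\pi[t_i\in H\text{ for all }i\in V]\le2^ke^{16zk}e^{-20zk}.
\]
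By a union bound over $V$, the probability that at least $k/2$ coordinates lie in $H$ is at most $(4e^{-4z})^k\le1/13$. The lemma follows.
\end{proof}

We state the main estimate in a form that allows small violations of the sign conditions, since we need this in Section~\ref{sec:upp}.

\begin{theorem}\label{thm:core}
Suppose that $k>18M^4$ and $D\le k\sigma z/4$. If $P$ has degree at most $D$ and $\ORT_k(t)P(t)\ge-1$ for all $t\in B^k$, then
\[
\|P\|\le100\,kM^2\mu(A)^k.
\]
\end{theorem}

\begin{proof}
Suppose not. Then $\theta=\mu(A)^k/\|P\|$ is less than $1/(100kM^2)$. For $U\subseteq[k]$, define
\[
\Omega_U=\{t:t_i\in-G\text{ for }i\in U,\ t_i\in A\text{ for }i\notin U\},\qquad\beta_U=\frac1{\|P\|}\sum_{t\in\Omega_U}\mu(t)P(t).
\]
Note that $\mu(\Omega_U)\le\theta\|P\|$. By hypothesis, $0\le|P|-P\le2$ on $A^k$. On $\Omega_U$ with $U\ne\emptyset$, we have $P\le1$ and hence $|P|\le-P+2$.

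Let $h=c_1w/\mu$, where $c_1$ is from Lemma~\ref{lem:cross}. Then $|h|\le M$ on $A$. Applying that lemma with $s=1$ in each coordinate of $U$ gives
\[
\beta_U=\frac1{\|P\|}\sum_{t\in A^k}\mu(t)P(t)\prod_{i\in U}h(t_i),
\]
and so
\begin{equation}\label{eq:beta}
\Big|\beta_U-\E_\pi\prod_{i\in U}h(t_i)\Big|\le2M^{|U|}\theta.
\end{equation}
We estimate the first two moments of $X=\sum_ih(t_i)$.

For $i\ne j$ we have $\beta_{\{i,j\}}\le\theta$. So Equation \eqref{eq:beta} gives $\E_\pi[h(t_i)h(t_j)]\le3M^2\theta$, and
\begin{equation}\label{eq:second}
\E_\pi X^2\le kM^2+3k^2M^2\theta\le2kM^2.
\end{equation}

Next, fix $i$. By Equation \eqref{eq:beta},
\[
\frac1{\|P\|}\sum_{t\in\Omega_{\{i\}}}\mu(t)|P(t)|\le-\beta_{\{i\}}+2\theta\le-\E_\pi h(t_i)+4M\theta.
\]
Apply Lemma~\ref{lem:cross} with $s=-1$ in coordinate $i$. Since $w=e^{-24z}\mu$ on $H$, we get
\[
\frac1{\|P\|}\sum_{t\in A^k,\ t_i\in G}\mu(t)P(t)\le\frac M{\|P\|}\sum_{t\in\Omega_{\{i\}}}\mu(t)|P(t)|+Me^{-24z}.
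\]
The left side is at least $\Pr_\pi[t_i\in G]-2\theta$, and $Me^{-24z}\le e^{-3}\le0.05$. Thus
\[
\Pr_\pi[t_i\in G]\le-M\,\E_\pi h(t_i)+6M^2\theta+0.05\le-M\,\E_\pi h(t_i)+0.11.
\]
Summing over $i$ and using Lemma~\ref{lem:local} gives $-M\,\E_\pi X\ge(6/13-0.11)k\ge k/3$. Together with Equation \eqref{eq:second}, this yields
\[
\frac{k^2}{9M^2}\le(\E_\pi X)^2\le\E_\pi X^2\le2kM^2.
\]
So $k\le18M^4$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:core}
If $k>18M^4$ and $D\le k\sigma z/4$, then no polynomial of degree at most $D$ sign represents $\ORT_k$ on $B^k$.
\end{corollary}

\begin{proof}
Such a polynomial has positive norm, so a large multiple of it would violate Theorem~\ref{thm:core}.
\end{proof}

\subsection{Lower bounds}

It remains to choose the parameters. Put $k_0=e^{200}$ and $C_0=16^{111}$, and note that $C_0<k_0^2$. For $k\ge k_0$, let $z_k=\lfloor(\ln k)/100\rfloor$. If $z\le z_k$, then $18M^4\le18k^{0.84}<k$.

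\begin{lemma}\label{lem:param}
Let $k\ge k_0$, let $1\le z\le z_k$ be an integer, and let $R\ge C_0$. There are integers $\sigma\ge111$ and $1\le D\le k\sigma z/4$ such that $A\subseteq[z,zR]$ and $D=\Omega(z\Lambda(k,R))$. If $R\ge C_0k^2$, we may take $D=\lfloor k\sigma z/4\rfloor$.
\end{lemma}

\begin{proof}
If $R\ge C_0k^2$, let $\sigma=\lfloor\log_{16}(R/k^2)\rfloor$ and $D=\lfloor k\sigma z/4\rfloor$. Then $2z+D\le k\sigma z$, so Equation \eqref{eq:range} gives $\max A\le4^\sigma\sigma^2k^2z\le16^\sigma k^2z\le zR$.

Otherwise, let $\sigma=111$ and $D=\lfloor z\sqrt{R/C_0}\rfloor$. Then $z\le D\le kz$, and $\max A\le9\cdot4^\sigma D^2/z\le zR$. Since $\Lambda(k,R)=O(\sqrt R)$ for all $k$ and $R$, we again have $D=\Omega(z\Lambda(k,R))$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:degree}]
Let $N=\lfloor n/2\rfloor$. If $N<C_0$, the claimed bound is a constant and there is nothing to prove. If $k<k_0$, the claimed bound is $O(\log n)$. It then follows from Theorem~\ref{thm:two}, since $F_{2,n}$ is a subfunction of $F_{k,n}$.

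In the remaining case, let $z=\min\{z_k,\lfloor N/C_0\rfloor\}$ and $R=N/z\ge C_0$. With the parameters of Lemma~\ref{lem:param}, we have $B\subseteq[-N,N]\setminus\{0\}$. So Fact~\ref{fact:sym} and Corollary~\ref{cor:core} give
\[
\sdeg(F_{k,n})=\Omega(z\Lambda(k,R)).
\]
If $n\ge2k^2\log k$, then $z=z_k$ and $R\ge n/\log k\ge2k^2$, and this is the claimed bound.

Now let $n<2k^2\log k$. Either $z=z_k$, or $R<2C_0$. In both cases $R=O(k^2)$, so $\Lambda(k,R)=\Omega(\sqrt R)$. The bound becomes $\Omega(\sqrt{Nz})=\Omega(\min\{n,\sqrt{n\log k}\})$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:margin}]
Take $\gamma_0=1/C_0$ and $R=1/\gamma$. For $k\ge k_0$, apply Lemma~\ref{lem:param} with $z=z_k$. Dividing by $zR$ maps $B^k$ into the domain, so Corollary~\ref{cor:core} gives the result.

For $k<k_0$, let $n=\lfloor(R-1)/2\rfloor$. Substituting $t_i=\gamma(2\sum_jx_{ij}-1)$ turns a sign representation of $\ORT_k$ into one of $F_{k,n}$. By Theorem~\ref{thm:two}, its degree is $\Omega(\log R)$, as required.
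\end{proof}

\subsection{Upper bounds}\label{sec:upper}

We use the construction of \cite{BRS95}. As in \cite{She18}, the numerator is allowed a larger degree than the denominator. The product of Chebyshev polynomials below is a standard device from small error approximation of \textsf{OR} (cf.~\cite{BCWZ99}).

Let $Y$ be a set of nonzero reals, and let $r=u/v$ be a rational function with $v>0$ on $\R$ and $\deg u\le\deg v+\Delta$, where $\Delta\ge 0$. Suppose that $0\le r<1/k$ on the positive points of $Y$ and that $r>1$ on its negative points. Then
\begin{equation}\label{eq:brs}
P(t)=\Big(1-\sum_{i=1}^kr(t_i)\Big)\prod_{i=1}^kv(t_i)
\end{equation}
is a polynomial of degree at most $k\deg v+\Delta$, and it sign represents $\ORT_k$ on $Y^k$.

Fix $R>1$. Call a function \emph{admissible} if it takes values in $[0,1]$ on $[0,R]$ and exceeds $1$ on $[-R,0)$. Products of admissible functions are admissible. For $a>0$, let $m_a=\lceil\sqrt{R/a}\,\rceil$. The following three functions are admissible.
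\begin{itemize}
\item $\rho_a(t)=(t-a)^2/(t^2+a^2)$. It vanishes at $a$ and is at most $1/4$ on $[a,2a]$.
\item $\kappa_a(t)=T_{m_a}(1-ct)^2$, where $c=(1-\cos\frac\pi{2m_a})/a\le\pi^2/(8m_a^2a)\le2/R$. It vanishes at $a$.
\item $\eta_a(t)=T_{m_a}(1+\frac{a-t}R)^2/T_{m_a}(1+\frac aR)^2$. It is at most $1/4$ on $[a,R]$, because $T_{m_a}(1+\frac aR)\ge2$.
\end{itemize}
In the rest of this subsection $z=\lceil\log k\rceil$, so that $4^{-z}<1/k$.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:degree}]
Let $t_i=2\sum_jx_{ij}-1$ and $R=2n+1$. Then $F_{k,n}(x)=\ORT_k(t)$, and each $t_i$ is a nonzero integer in $[-R,R]$.

If $n\ge2k^2\log k$, let $s\ge0$ be the least integer with $2^sz\ge R/k^2$, and take
\[
r=\prod_{a=1}^z\rho_a\cdot\prod_{0\le q<s}(\rho_{2^qz})^z\cdot(\eta_{2^sz})^z.
\]
This function is admissible, vanishes at $1,\dots,z$, and is at most $4^{-z}$ on $[z,R]$. Here $\deg v=2z(s+1)$ and $\Delta\le2zk$. So $P$ has degree $O(kz(s+1))$, which is the claimed bound.

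For the second case, note first that $\sum_i\MAJ_n(x_i)-k+1$ sign represents $F_{k,n}$ with degree at most $n$. This suffices if $z>R$. If $z\le R$, we may also take the polynomial $r=(\eta_z)^z\prod_{a=1}^z\kappa_a$, with $v=1$. Its degree is $2zm_z+2\sum_{a\le z}m_a=O(\sqrt{Rz})=O(\sqrt{n\log k})$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:margin}]
Rescale so that $1\le|t_i|\le R=1/\gamma$, and take $r=(\eta_{2^s})^z\prod_{0\le q<s}(\rho_{2^q})^z$. Then $P$ has degree at most $2kzs+2z\lceil\sqrt{R/2^s}\,\rceil$. Choose $s=\lceil\log(R/k^2)\rceil$ if $R\ge2k^2$, and $s=0$ otherwise.
\end{proof}

\section{Monomial complexity and discrepancy}\label{sec:pp}

In this section we prove Theorem~\ref{thm:pp}.

\subsection{Lifting by a large selector}

Let $L=2^l\ge2$. The selector $\SEL_L$ takes an address $\alpha\in\pmo^l$ and data bits $u_a\in\pmo$ indexed by $a\in\pmo^l$, and outputs $u_\alpha$. Its multilinear form is
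\begin{equation}\label{eq:sel}
\SEL_L(\alpha,u)=\frac1L\sum_{a\in\pmo^l}\ \sum_{J\subseteq[l]}u_a\prod_{j\in J}a_j\alpha_j.
\end{equation}
This has $L^2$ distinct nonconstant monomials, each with coefficient $\pm1/L$.

The next lemma is the argument of Krause and Pudl\'ak \cite{KP97}, run with this selector.

\begin{lemma}\label{lem:kp}
If $\sdeg(f)=d$, then $\mon(f\circ\SEL_L)\ge L^d$ and $\mar(f\circ\SEL_L)\le L^{-d}$.
\end{lemma}

\begin{proof}
Let $p$ have weight at most $1$ and satisfy $(f\circ\SEL_L)\,p\ge\delta>0$. Fix all the addresses, and average $p$ over the data bits that are not selected. The result is a polynomial $p'$ in the selected bits with $fp'\ge\delta$. A monomial of $p$ survives the averaging only if all its data bits are selected.

Call a monomial \emph{long} if it contains at least $d$ data bits. For every choice of addresses, the surviving long monomials have total weight at least $\delta$. Otherwise, deleting them from $p'$ would leave a sign representation of $f$ of degree less than $d$. Under uniformly random addresses, each long monomial survives with probability at most $L^{-d}$. Taking the expected weight of the survivors gives $\delta\le L^{-d}$. Taking their expected number shows that $p$ has at least $L^d$ monomials.
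\end{proof}

The following embedding extends to larger selectors the one used in \cite{CM17} for $L=2$.

\begin{lemma}\label{lem:embed}
Let $n\ge mL^2$ and $g=F_{k,m}\circ\SEL_L$. Then
\[
\mon(F_{k,n})\ge\mon(g),\qquad\mar(F_{k,n})\le\mar(g),\qquad\sr(F_{k,n}\circ\XOR)\ge\sr(g\circ\XOR).
\]
\end{lemma}

\begin{proof}
By Equation \eqref{eq:sel}, $L$ times the sum of the $m$ selectors in a block is a sum of $mL^2$ signed monomials. Add $n-mL^2$ constants from $\pmo$ whose sum is $0$ or $-1$. Since $L\ge2$, this does not affect whether the total is positive. So $g$ is obtained from $F_{k,n}$ by replacing each variable with a signed monomial $s\chi$, possibly a constant.

Such a substitution increases neither the number of monomials nor the weight of a polynomial, which gives the first two inequalities. Also, $s\chi(xy)=(s\chi(x))\cdot\chi(y)$. Hence $g\circ\XOR$ is a submatrix of $F_{k,n}\circ\XOR$, up to repeating rows and columns, which gives the third.
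\end{proof}

\subsection{Tight bounds}

\begin{lemma}\label{lem:weight}
For $k,n\ge2$, each of $\mon(F_{k,n})$, $1/\mar(F_{k,n})$ and $\sr(F_{k,n}\circ\XOR)$ is at most $n^{O(k\log k\log n)}$.
\end{lemma}

\begin{proof}
Use Equation \eqref{eq:brs} with $t_i=2\sum_jx_{ij}-1$ and $r=\prod_{0\le q<s}(\rho_{2^q})^z$, where $R=2n+1$, $s=\lceil\log R\rceil$ and $z=\lceil\log k\rceil$. The numerator and the denominator of each $\rho_{2^q}(t_i)$ are integer polynomials in $x$ of weight at most $4R^2$. So $F_{k,n}$ is sign represented by an integer polynomial of weight at most $W=(k+1)(4R^2)^{kzs}$. This polynomial has at most $W$ monomials, and its values are nonzero integers, so $\mar(F_{k,n})\ge1/W$. Each monomial composed with $\XOR$ has rank $1$, so the sign rank is at most $W$ as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pp}]
We may assume that $n$ is large in terms of $\epsilon$. Let $L$ be the largest power of two that is at most $n^{\epsilon/2}$, and let $m=\lfloor n/L^2\rfloor$. Then $m/(k^2\log k)\ge n^{\epsilon/2}$, so Theorem~\ref{thm:degree} gives $\sdeg(F_{k,m})=\Omega(k\log k\log n)$. By Lemmas~\ref{lem:kp}, \ref{lem:embed} and~\ref{lem:weight}, both $\mon(F_{k,n})$ and $1/\mar(F_{k,n})$ are $n^{\Theta(k\log k\log n)}$. Theorems~\ref{thm:klauck} and~\ref{thm:cm} now give the $\PP$ complexity.
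\end{proof}

\section{Sign rank of intersections of majorities}\label{sec:upp}

In this section we prove Theorem~\ref{thm:upp}. Let $m$ be sufficiently large, and let $k_0\le k\le m^{1/3}$. Apply Lemma~\ref{lem:param} with $z=z_k$ and $R=\lfloor m/2\rfloor/z\ge C_0k^2$. We obtain nodes $A\subseteq[1,\lfloor m/2\rfloor]$ and a degree
\[
D=\lfloor k\sigma z/4\rfloor=\Omega(k\log k\log m)
\]
for which Theorem~\ref{thm:core} applies. Note that $k\sigma z\le5D$ and $2k\le D$. Write $F=F_{k,m}$. All expectations in this section are over the uniform distribution.

\subsection{A smooth dual witness}

\begin{lemma}\label{lem:bounded}
If $p$ has degree at most $D$ and $Fp\ge-1$ everywhere, then $\E[Fp]\le m^{15D}$.
\end{lemma}

\begin{proof}
Let $P$ be the symmetrization of $p$ from Fact~\ref{fact:sym}. Then $\E[Fp]=\E[F(x)P(t(x))]$, and $\ORT_k(t)P(t)\ge-1$ on $B^k$. Since $M^2\le k$, Theorem~\ref{thm:core} gives
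\begin{equation}\label{eq:pointwise}
\mu(t)|P(t)|\le100k^2\mu(A)^k\qquad\text{for all }t\in A^k.
\end{equation}

We need crude bounds on the weights. The nodes are distinct positive integers, so $\mu\le1$ on $G$. The operator $\Pi$ maps the indicator of $G_0$ to the constant $1$, so $\mu(H)\le\mu(G_0)$ by Lemma~\ref{lem:proj}. Thus $\mu(A)\le2|G|\le m$.

List $A$ as $a_0<a_1<\cdots$. If $a_j\in H$, then $|Z_H'(a_j)|\le\prod_{a\in H\setminus\{a_j\}}|1-a_j/a|\le m^j$, because the factors with $a>a_j$ are at most $1$. By Definition~\ref{def:nodes}, it follows that $\mu(a_j)\ge m^{-(2\sigma z+1+j)}$ for every $j$, whether $a_j$ lies in $G$ or in $H$. So whenever $j_1+\dots+j_k\le D$, Equation \eqref{eq:pointwise} gives
\begin{equation}\label{eq:grid}
|P(a_{j_1},\dots,a_{j_k})|\le100k^2m^{2k\sigma z+2k+D}\le m^{13D}.
\end{equation}

Now expand $P$ in the Newton basis:
\[
P(t)=\sum_{j_1+\dots+j_k\le D}P_j\prod_{i=1}^k\ \prod_{0\le l<j_i}(t_i-a_l).
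\]
The coefficient $P_j$ is a divided difference, taken at the nodes $a_0,\dots,a_{j_i}$ in each coordinate $i$. It is a linear combination of $\prod_i(j_i+1)\le2^D$ of the values in Equation \eqref{eq:grid}. The coefficients of this combination have absolute value at most $1$, since the nodes are distinct integers. The expansion has at most $2^{D+k}\le4^D$ terms, and $|t_i-a_l|\le m$ when $|t_i|\le\lceil m/2\rceil$. Hence $|P(t(x))|\le8^Dm^{14D}\le m^{15D}$ for every $x$.
\end{proof}

\begin{corollary}\label{cor:smooth}
There is a function $\psi:(\pmo^m)^k\to\R$ such that $F\psi\ge1$ everywhere, $\E|\psi|\le2m^{15D}$, and $\widehat\psi(S)=0$ whenever $|S|\le D$.
\end{corollary}

\begin{proof}
Consider the linear program that maximizes $\E[Fp]$ over polynomials $p$ of degree at most $D$, subject to $-F(x)p(x)\le1$ for all $x$. It is feasible, and its value is at most $m^{15D}$ by Lemma~\ref{lem:bounded}. Its dual minimizes $\E\varphi$ over functions $\varphi\ge0$ such that $-\E[\varphi Fp]=\E[Fp]$ for all $p$ of degree at most $D$. Let $\varphi$ be an optimal dual solution, and take $\psi=(1+\varphi)F$.
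\end{proof}

\subsection{A lower bound for $F_{k,n}\circ\XOR$}

\begin{proof}[Proof of Theorem~\ref{thm:upp}]
The upper bound is in Lemma~\ref{lem:weight}. For the lower bound we may assume that $n$ is large. Let $m=\lfloor(n/4)^{1/33}\rfloor$, so that $k\le n^{1/100}\le m^{1/3}$. Let $L$ be the power of two with $m^{16}\le L<2m^{16}$. Then $mL^2\le n$.

Take $\psi$ from Corollary~\ref{cor:smooth}, and let $\Psi=\psi\circ\SEL_L$. Then $\Psi$ sign represents $F\circ\SEL_L$, and $|\Psi|\ge1$ everywhere. By Equation \eqref{eq:sel}, the term of $\psi$ indexed by $S$ expands into distinct monomials with coefficients $\pm\widehat\psi(S)L^{-|S|}$. Each of these monomials involves exactly the selectors indexed by $S$, so different sets $S$ contribute different monomials. Hence every coefficient of $\Psi$ has absolute value at most
\[
2m^{15D}L^{-(D+1)}\le m^{-D}.
\]
By Theorem~\ref{thm:forster} and Lemma~\ref{lem:embed},
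\[
\sr(F_{k,n}\circ\XOR)\ge m^D=n^{\Omega(k\log k\log n)}.\qedhere
\]
\end{proof}

\end{document}
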